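\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Rectifiability of harmonic measure without singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic measure, absolute continuity, rectifiability, Green function, blow-ups}
\subjclass[2020]{31B05, 31A15, 28A75, 28A78}

\begin{abstract}
Let $n\geq1$, let $\Omega\subsetneq\R^{n+1}$ be a domain, and let $E\subset\partial\Omega$ have finite $\HH^n$-measure. We give a short proof of the fact that harmonic measure is $n$-rectifiable on $E$ whenever it is absolutely continuous with respect to $\HH^n$ there. The proof consists of an integration by parts and a blow-up of the Green function. It uses no singular integrals and requires no porosity.
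\end{abstract}

\maketitle

\section{Introduction}

Whether the harmonic measure $\omega$ of a domain $\Omega\subset\R^{n+1}$ is absolutely continuous with respect to the Hausdorff measure $\HH^n$ depends to a large extent on the rectifiability of $\partial\Omega$. Here a measure is called {\it $n$-rectifiable} if it vanishes outside a countable union of (possibly rotated) $n$-dimensional Lipschitz graphs, and a set $E$ is called $n$-rectifiable if $\HH^n|_E$ is. For simply connected planar domains, Bishop and Jones \cite{BJ} localized the theorem of F.\ and M.\ Riesz by showing that $\omega\ll\HH^1$ on any curve of finite length. In higher dimensions, absolute continuity holds for Lipschitz domains by Dahlberg's theorem \cite{Da}, although an example of Wu \cite{Wu} rules out a direct analogue of \cite{BJ}.

In the opposite direction, one would like to deduce rectifiability from absolute continuity. For Ahlfors regular boundaries, quantitative results of this kind are due to Lewis and Vogel \cite{LV}, to Hofmann, Martell and Uriarte-Tuero \cite{HMU}, and to Hofmann, Le, Martell and Nystr\"om \cite{HLMN}; see \cite{ABHM} for a qualitative one. Azzam, Mourgoglou and Tolsa \cite{AMT} treated any set $E\subset\partial\Omega$ of finite $\HH^n$-measure around which $\partial\Omega$ is {\it porous}, in the sense that each small ball centered on $E$ contains a ball of comparable radius that misses $\partial\Omega$. Hofmann, Martell, Mayboroda, Tolsa and Volberg \cite{HMMTV} then removed the porosity, and the two papers were published together as \cite{AHM}.

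The proofs in \cite{AMT,HMMTV,AHM} bound the maximal Riesz transform of $\omega$ by a stopping time argument on the David--Mattila lattice, and then appeal to two deep theorems. One is the non-homogeneous $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTV}. The other is the solution of the David--Semmes problem in codimension one by Nazarov, Tolsa and Volberg \cite{NToV1,NToV2} (or the David--L\'eger theorem \cite{Le} if $n=1$). To our knowledge, all earlier proofs, with or without porosity, go through the Riesz transform. See \cite{PT,To} for recent accounts.

The purpose of this paper is to give an elementary proof of this result, which reads as follows.

\begin{theorem}\label{teo1}
Let $n\geq1$, let $\Omega\subsetneq\R^{n+1}$ be a domain, and let $\omega$ be its harmonic measure with pole at $p\in\Omega$. Let $E\subset\partial\Omega$ satisfy $\HH^n(E)<\infty$. If $\omega|_E\ll\HH^n|_E$, then there are countably many $n$-dimensional Lipschitz graphs which cover $\omega$-almost all of $E$.
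\end{theorem}

Some comments are in order.
\begin{enumerate}
\item Since porosity is not assumed, Theorem \ref{teo1} contains the main theorem of \cite{AMT}. It is Theorem 1.1(a) of \cite{AHM}, and only the proof is new.
\item Besides basic real analysis and potential theory, we use only the four classical facts listed in Section \ref{secnot}. We need no singular integrals, dyadic lattices or stopping times, and no form of Bourgain's estimate for harmonic measure. The Lipschitz graphs come directly from a cone condition.
\item Neither the plane nor the irregular boundary points require a separate argument.
\end{enumerate}

As in \cite{AMT,AHM}, the theorem has a counterpart for the reverse absolute continuity.

\begin{corollary}
If $E\subset\partial\Omega$ is a Borel set with $\HH^n(E)<\infty$ and $\HH^n|_E\ll\omega$, then $E$ is $n$-rectifiable.
\end{corollary}

To see this, write $\HH^n|_E=g\,\omega$ and apply Theorem \ref{teo1} to $E\cap\{g>0\}$. This set has full $\HH^n$-measure in $E$, and on it the two measures have the same null sets.

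\section{Some notation and classical facts}\label{secnot}

The notation $a\lesssim b$ stands for $a\leq Cb$, where $C$ may depend on $n$ and on the number $M$ fixed in Section \ref{secgreen}. Balls $B(x,r)$ are open, $m$ is Lebesgue measure in $\R^{n+1}$, and $t^+=\max(t,0)$. We denote by $\EE$ the fundamental solution of $-\Delta$, which is a multiple of $|y|^{1-n}$ if $n\geq2$ and equals $-\frac1{2\pi}\log|y|$ if $n=1$. For a finite Borel measure $\nu$ we put
$$\Theta^*(\nu,x)=\limsup_{r\to0}\frac{\nu(B(x,r))}{r^n}.$$

\subsection*{Densities}
Let $A$ be a Borel set and $0<\lambda<\infty$. If $\Theta^*(\nu,\cdot)\geq\lambda$ on $A$, then $\lambda\HH^n(A)\lesssim\nu(A)$, and if $\Theta^*(\nu,\cdot)\leq\lambda$ on $A$, then $\nu(A)\lesssim\lambda\HH^n(A)$ \cite[Theorem 6.9]{Ma}. Consequently,
\begin{align}
&\Theta^*(\nu,x)<\infty &&\text{for $\HH^n$-a.e.\ $x\in\R^{n+1}$,}\label{eqd1}\\
&\Theta^*(\nu,x)=0 &&\text{for $\HH^n$-a.e.\ $x\in A$, if $\nu(A)=0$,}\label{eqd2}\\
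&\Theta^*(\nu,x)>0 &&\text{for $\nu$-a.e.\ $x\in A$, if $\HH^n(A)<\infty$.}\label{eqd3}
\end{align}

\subsection*{Lebesgue points}
If $\theta\in L^1(\nu)$, then for $\nu$-a.e.\ $x$ we have
\begin{equation}\label{eqleb}
\int_{B(x,r)}|\theta-\theta(x)|\,d\nu=o\bigl(\nu(B(x,r))\bigr)\quad\text{as $r\to0$.}
\end{equation}
See \cite[Chapter 2]{Ma}.

\subsection*{Regularized distance}
Let $F\neq\varnothing$ be closed and write $d_F=\dist(\cdot,F)$. By \cite[Chapter VI, Theorem 2]{St}, there is $\delta\in C^\infty(\R^{n+1}\setminus F)$ such that
\begin{equation}\label{eqdelta}
d_F\lesssim\delta\leq\tfrac12 d_F,\qquad|\nabla^j\delta|\lesssim d_F^{1-j}\quad(j=1,2,3).
\end{equation}

\subsection*{Harmonic measure}
If $\Omega$ is bounded, then $\omega$ is a probability measure on $\partial\Omega$, and by Perron's construction
\begin{equation}\label{eqperron}
\int f\,d\omega\leq f(p)\quad\text{for every $f\in C(\overline\Omega)$ superharmonic in $\Omega$.}
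\end{equation}
In particular, equality holds for harmonic $f$. If $\Omega$ is unbounded, let $\omega_N$ be the harmonic measure with pole $p$ of the component $\Omega_N$ of $\Omega\cap B(p,N)$ that contains $p$. Then
\begin{equation}\label{eqexh}
\omega_N(A)\nearrow\omega(A)\quad\text{as $N\to\infty$, for all Borel sets $A\subset\partial\Omega$.}
\end{equation}
This is the usual construction of $\omega$ by exhaustion; see \cite{PT} or \cite[Section 4.2]{AHM}.

\section{The strategy}

It is enough to consider a compact set $F\subset E$ on which $\omega$ has positive upper density and satisfies $\omega(B(x,r))\leq Mr^n$. Mollifying the Green function at scale $d_F$, we get a Lipschitz function $v\geq0$ which vanishes on $F$ and is harmonic off $F$ up to an integrable error. After this step the rest of $\partial\Omega$ plays no role.

Next we consider the bounded vector fields
$$\psi(\nabla v)\,\nabla v-v\,\nabla\bigl(\psi(\nabla v)\bigr),\qquad\psi\in C^2(\R^{n+1}).$$
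Because $\HH^n(F)<\infty$, their divergences turn out to be measures. We use this twice. The choice $\psi(\xi)=|\xi|^2$ shows that $v|\nabla^2v|^2$ is locally integrable, so that at almost every $x\in F$ each blow-up of $v$ is a sum of at most two functions $\ell^+$ with $\ell$ affine. This alone does not prevent the slopes from turning or decaying slowly as the scale changes. However, the density on $F$ of the divergence determines an average of $\psi$ over the slopes, and at a Lebesgue point this average is the same for all nonzero blow-ups. It follows that $v$ grows linearly along a fixed ray from $x$. Since $v\lesssim d_F$, a cone around this ray misses $F$ near $x$, which gives rectifiability.

Several of these ideas have been used before. Integrating second derivatives of the Green function against the Green function itself, in order to find scales where it is almost affine on a half-space, is the method of Lewis and Vogel \cite{LV}, developed in \cite{HLMN}; see also \cite{ABHM}. These works, which assume Ahlfors regularity, are the closest to ours in technique. Blowing up a family of nonlinear vector fields whose divergences are measures follows the pattern of De Lellis and Otto \cite{DO} for the eikonal equation. The use of a differentiation theorem to control all small scales at once is also reminiscent of Mattila and Verdera \cite{MV}. As for the preparatory steps, the Fubini argument in Lemma \ref{lemzero} comes from \cite[Lemma 3.1]{AHM}, and Lemma \ref{lemdiv} is the classical covering argument of Painlev\'e. Badger and Jain \cite[Section 2]{BaJ}, in their work on the dimension of harmonic measure, prepare the Green function much as we do in Section \ref{secgreen}: they derive its decay from the growth of $\omega$ on a compact set $F$, and spread out the remaining mass at scale $d_F$.

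\section{Harmonic measure and the smoothed Green function}\label{secgreen}

Until Section \ref{secend} we assume that $\Omega$ is bounded. For $y\neq p$ let
$$u(y)=\EE(y-p)-\int\EE(y-z)\,d\omega(z).$$
This function is subharmonic in $\R^{n+1}\setminus\{p\}$, and in $\Omega$ it is the Green function. For $M\geq1$ consider the compact set
$$S_M=\{x\in\partial\Omega:\ \omega(B(x,r))\leq Mr^n\text{ for all }r>0\}.$$

\begin{lemma}\label{lemzero}
We have $u\geq0$ in $\R^{n+1}\setminus\{p\}$, and $u=0$ $\omega$-a.e.\ on $S_M$.
\end{lemma}

\begin{proof}
For the first assertion, apply \eqref{eqperron} to $\min(\EE(y-\cdot),N)$ and let $N\to\infty$. For the second, let $\nu=\omega|_{S_M}$. Then $\nu(B(y,r))\leq M(2r)^n$ for all $y$ and $r$, so $\int_{B(y,r)}|\EE(y-z)|\,d\nu(z)\to0$ as $r\to0$, uniformly in $y$. Hence $f=\EE*\nu$ is continuous in $\R^{n+1}$. It is also harmonic in $\Omega$, and so by Fubini's theorem and \eqref{eqperron},
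\[\int u\,d\nu=f(p)-\int f\,d\omega=0.\qedhere\]
\end{proof}

We now fix $M$ and a nonempty compact set $F\subset S_M$ such that
\begin{equation}\label{eqF}
\HH^n(F)<\infty,\qquad u=0\ \text{ on }F,\qquad\Theta^*(\omega,\cdot)>0\ \text{ on }F.
\end{equation}
We write $\sigma=\HH^n|_F$, $r_0=d_F(p)/4$ and $U=\{d_F<r_0\}$. Since $m(F)=0$, a function on $U\setminus F$ is defined $m$-a.e.\ in $U$.

\begin{lemma}\label{lemv}
There is a function $v:U\to[0,\infty)$, vanishing on $F$ and $C^\infty$ in $U\setminus F$, such that
\begin{itemize}
\item[(a)] $|\nabla^jv|\lesssim d_F^{1-j}$ in $U\setminus F$ for $j=0,1,2$;
\item[(b)] $\int_U\bigl(|\Delta v|+d_F|\nabla\Delta v|\bigr)\,dm<\infty$, the derivatives being taken in $U\setminus F$;
\item[(c)] $\limsup_{y\to x}v(y)/|y-x|>0$ for every $x\in F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in F$ and $0<r\leq2r_0$. For $z\neq x$, the mean of $\EE(\cdot-z)$ over $\partial B(x,r)$ equals $\EE(x-z)-c_n\int_0^r\chi_{B(x,t)}(z)\,t^{-n}\,dt$, where $1/c_n$ is the area of the unit sphere. As $u(x)=0$, we obtain Jensen's formula
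\begin{equation}\label{eqjensen}
\frac1{\HH^n(\partial B(x,r))}\int_{\partial B(x,r)}u\,d\HH^n=c_n\int_0^r\frac{\omega(B(x,t))}{t^n}\,dt.
\end{equation}
The right side is at most $c_nMr$, and therefore
\begin{equation}\label{eqmean}
\int_{B(x,r)}u\,dm\lesssim r^{n+2}.
\end{equation}
Take a radial function $\rho\in C_c^\infty(B(0,1))$ with $\rho\geq0$ and $\int\rho\,dm=1$, and let $\rho_t=t^{-n-1}\rho(\cdot/t)$. With $\delta$ as in \eqref{eqdelta}, set $v=0$ on $F$ and
$$v(y)=\int\rho_{\delta(y)}(y-z)\,u(z)\,dm(z)\quad\text{for }y\in U\setminus F.$$

(a) By \eqref{eqdelta}, $|\nabla_y^j[\rho_{\delta(y)}(y-z)]|\lesssim d_F(y)^{-n-1-j}$. This derivative vanishes unless $z\in B(x,2d_F(y))$, where $x$ is a point of $F$ nearest to $y$. So (a) follows from \eqref{eqmean} and $u\geq0$.

(b) Let $K(y,z)=(\EE*\rho_{\delta(y)})(y-z)$, which is smooth in $(U\setminus F)\times\R^{n+1}$. On the open set where $|y-z|>\delta(y)$, the mean value property gives $K(y,z)=\EE(y-z)$, and hence $\Delta_yK=0$. In particular $K(y,p)=\EE(y-p)$, so that
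$$v(y)=\EE(y-p)-\int K(y,z)\,d\omega(z).$$
By scaling,
$$K(y,z)=\delta(y)^{1-n}\,(\EE*\rho)\Bigl(\frac{y-z}{\delta(y)}\Bigr),$$
with the additional term $-\frac1{2\pi}\log\delta(y)$ if $n=1$. Since $\EE*\rho$ is smooth, \eqref{eqdelta} shows that $|\nabla_y^jK(y,z)|\lesssim d_F(y)^{1-n-j}$ for $j=2,3$ when $|y-z|\leq\delta(y)$. Thus
$$|\Delta v(y)|+d_F(y)\,|\nabla\Delta v(y)|\lesssim\frac{\omega\bigl(\{z:|y-z|\leq d_F(y)/2\}\bigr)}{d_F(y)^{n+1}}.$$
If $|y-z|\leq d_F(y)/2$, then $\frac12d_F(y)\leq d_F(z)\leq\frac32d_F(y)$. In particular $z\notin F$ and $|y-z|\leq d_F(z)$. By Fubini's theorem, the integral in (b) is then at most a constant times
$$\int_{\partial\Omega\setminus F}\frac{m(B(z,d_F(z)))}{d_F(z)^{n+1}}\,d\omega(z)\lesssim1.$$

(c) Since $u$ is subharmonic and $\rho$ is radial, $v\geq u$ in $U$. For small $r$, \eqref{eqjensen} then yields
$$\frac1r\sup_{\partial B(x,2r)}v\geq\frac{c_n}r\int_r^{2r}\frac{\omega(B(x,t))}{t^n}\,dt\gtrsim\frac{\omega(B(x,r))}{r^n},$$
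and (c) follows because $\Theta^*(\omega,x)>0$.
\end{proof}

Note that $v$ is Lipschitz on every ball contained in $U$. Indeed, if a segment $[y,y']\subset U$ misses $F$ we integrate $\nabla v$ along it, and otherwise $v(y)+v(y')\lesssim d_F(y)+d_F(y')\leq|y-y'|$. The same argument applies to any $w\in C^1(U\setminus F)$, extended by zero to $F$, for which $w/d_F$ and $\nabla w$ are bounded.

\section{Integration by parts across $F$}

\begin{lemma}\label{lemdiv}
Let $X$ be a bounded $C^1$ vector field in $U\setminus F$, and let $f=\dv X$ there. Suppose that $f^+\in L^1_{\rm loc}(U)$. Then $f\in L^1_{\rm loc}(U)$, and there is $\theta\in L^\infty(\sigma)$ such that
$$-\int X\cdot\nabla\vphi\,dm=\int\vphi f\,dm+\int\vphi\,\theta\,d\sigma\quad\text{for all }\vphi\in C_c^\infty(U).$$
\end{lemma}

\begin{proof}
We may assume that $|X|\leq1$. Given $\vphi$ and $\ve>0$, cover the compact set $F\cap\supp\vphi$ by finitely many balls $B(x_i,r_i)$ centered on it, with $r_i<\ve$ and $\sum_ir_i^n\lesssim\sigma(\supp\vphi)+\ve$. Take $\eta_i\in C_c^\infty(B(x_i,2r_i))$ with $0\leq\eta_i\leq1$, $\eta_i=1$ on $B(x_i,r_i)$ and $|\nabla\eta_i|\lesssim1/r_i$, and let $\zeta_\ve=\prod_i(1-\eta_i)$. Then $\int|\nabla\zeta_\ve|\,dm\lesssim\sum_ir_i^n$, and $\zeta_\ve\to1$ pointwise off $F$ as $\ve\to0$. The field $\zeta_\ve\vphi X$ has compact support in $U\setminus F$, so its divergence has integral zero. Hence
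\begin{equation}\label{eqcut}
\left|\int\zeta_\ve\,(\vphi f+X\cdot\nabla\vphi)\,dm\right|=\left|\int\vphi\,X\cdot\nabla\zeta_\ve\,dm\right|\lesssim\|\vphi\|_\infty\bigl(\sigma(\supp\vphi)+\ve\bigr).
\end{equation}
For $\vphi\geq0$, this and the hypothesis on $f^+$ show that $\int\zeta_\ve\,\vphi\,(-f)^+\,dm$ stays bounded as $\ve\to0$. By Fatou's lemma, $f\in L^1_{\rm loc}(U)$.

We can now let $\ve\to0$ in \eqref{eqcut} for any $\vphi$, by dominated convergence. The functional $T\vphi=-\int(\vphi f+X\cdot\nabla\vphi)\,dm$ therefore satisfies $|T\vphi|\lesssim\|\vphi\|_\infty\,\sigma(\supp\vphi)$. So $T$ is a signed measure with $|T|(O)\lesssim\sigma(O)$ for all open sets $O\subset U$. By outer regularity the same holds for Borel sets, and the Radon--Nikodym theorem gives $T=\theta\sigma$ with $\theta$ bounded.
\end{proof}

\begin{lemma}\label{lemparts}
We have $v|\nabla^2v|^2\in L^1_{\rm loc}(U)$. Moreover, for every $\psi\in C^2(\R^{n+1})$ there are $f_\psi\in L^1_{\rm loc}(U)$ and $\theta_\psi\in L^\infty(\sigma)$ such that $h=\psi(\nabla v)$ satisfies
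\begin{equation}\label{eqparts}
\int\bigl(vh\,\Delta\vphi+2v\,\nabla h\cdot\nabla\vphi\bigr)\,dm=\int\vphi f_\psi\,dm+\int\vphi\,\theta_\psi\,d\sigma\quad\text{for all }\vphi\in C_c^\infty(U).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lemv}(a), $\nabla v$, $h$ and $v\nabla h$ are bounded. Thus $X=h\nabla v-v\nabla h$ is a bounded $C^1$ field in $U\setminus F$. Its divergence there is $h\Delta v-v\Delta h$, that is,
$$f_\psi:=h\,\Delta v-v\,(\nabla\psi)(\nabla v)\cdot\nabla\Delta v-v\sum_{i,j}(\partial_i\partial_j\psi)(\nabla v)\,\nabla\partial_iv\cdot\nabla\partial_jv.$$
The first two terms are integrable in $U$ by Lemma \ref{lemv}(a) and (b). When $\psi(\xi)=|\xi|^2$, the last term is $-2v|\nabla^2v|^2$, which is nonpositive because $v\geq0$. So Lemma \ref{lemdiv} applies and shows that $v|\nabla^2v|^2\in L^1_{\rm loc}(U)$.

For general $\psi$, the last term is bounded in modulus by a multiple of $v|\nabla^2v|^2$. Hence $f_\psi\in L^1_{\rm loc}(U)$, and Lemma \ref{lemdiv} provides $\theta_\psi$. To get \eqref{eqparts}, write $X=\nabla(vh)-2v\nabla h$ and integrate by parts once more. This is allowed since $vh$ is locally Lipschitz in $U$, by the remark after Lemma \ref{lemv}.
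\end{proof}

\section{The good points and their blow-ups}

Let $e_1,\dots,e_{n+1}$ be the standard basis. We denote by $\Psi$ the finite family of $C^2$ functions made up of the constant $1$ and the functions
$$\psi_e(\xi)=\bigl((\xi\cdot e)^+\bigr)^3,\qquad e\in\{\pm e_1,\dots,\pm e_{n+1}\}.$$
We call $x\in F$ {\it good} if, for each $\psi\in\Psi$,
\begin{equation}\label{eqgood}
\int_{B(x,r)}\bigl(v|\nabla^2v|^2+|f_\psi|\bigr)\,dm+\int_{B(x,r)}|\theta_\psi-\theta_\psi(x)|\,d\sigma=o(r^n)\quad\text{as }r\to0.
\end{equation}
Then $\HH^n$-almost every point of $F$ is good. For the first integral, apply \eqref{eqd2} with $A=F$ to the measure $(v|\nabla^2v|^2+|f_\psi|)\,m$, restricted to a compact neighborhood of $F$ in $U$. For the second, apply \eqref{eqleb} and \eqref{eqd1} to $\sigma$.

A {\it blow-up} at $x\in F$ is a locally uniform limit $V:\R^{n+1}\to[0,\infty)$ of functions
$$v_k(y)=\frac{v(x+r_ky)}{r_k},\qquad r_k\to0^+.$$
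These functions vanish at $0$, and on any fixed ball they are uniformly Lipschitz for large $k$. So $V(0)=0$, and by the Arzel\`a--Ascoli theorem every sequence $r_k\to0^+$ has a subsequence that produces a blow-up. Choosing $r_k=|y_k-x|$, where $y_k$ realizes the upper limit in Lemma \ref{lemv}(c), we see that some blow-up at $x$ is not identically zero.

\begin{lemma}\label{lemblow}
Let $x$ be good. There are numbers $\lambda_\psi$, $\psi\in\Psi$, such that every blow-up $V\not\equiv0$ at $x$ has the following properties.
\begin{itemize}
\item[(a)] $V=\sum_i\ell_i^+$, where the sum has one or two terms, the $\ell_i$ are nonconstant affine functions, and the half-spaces $\{\ell_i>0\}$ are disjoint.
\item[(b)] Let $P_i=\{\ell_i=0\}$. For each $i$ and each $\psi\in\Psi$,
$$\sum_{j:\,P_j=P_i}|\nabla\ell_j|\,\bigl(\psi(\nabla\ell_j)-\lambda_\psi\bigr)=0.$$
\end{itemize}
\end{lemma}

We stress that $\lambda_\psi$ does not depend on $V$.

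\begin{proof}
Let $V=\lim v_k\not\equiv0$. By \eqref{eqgood}, for every $R>0$,
\begin{equation}\label{eqhess}
\int_{B(0,R)}v_k|\nabla^2v_k|^2\,dm=\frac1{r_k^n}\int_{B(x,Rr_k)}v|\nabla^2v|^2\,dm\to0.
\end{equation}
Let $B$ be a ball whose closure lies in $\{V>0\}$. For large $k$ the functions $v_k$ are bounded below on $B$ by a positive constant, so they are smooth there and $\nabla^2v_k\to0$ in $L^2(B)$. Hence $V$ is affine on $B$. Since $\nabla v_k\to\nabla V$ weakly, Poincar\'e's inequality also gives
\begin{equation}\label{eqgrad}
\nabla v_k\to\nabla V\quad\text{in }L^2(B).
\end{equation}
It follows that on each component $D$ of $\{V>0\}$, $V$ coincides with an affine function $\ell$. This function vanishes on $\partial D$, which is nonempty because $V(0)=0$. So $\ell$ is nonconstant, and $D$ is open and relatively closed in $\{\ell>0\}$. Thus $D=\{\ell>0\}$. At most two open half-spaces can be pairwise disjoint, and (a) follows.

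To prove (b), fix $\psi\in\Psi$ and set
$$h_k=\psi(\nabla v_k),\qquad V_\psi=\sum_i\psi(\nabla\ell_i)\,\ell_i^+.$$
The $h_k$ are uniformly bounded. Using \eqref{eqgrad} on $\{V>0\}$, and $v_k\to0$ on $\{V=0\}$, we get $v_kh_k\to V_\psi$ in $L^1_{\rm loc}(\R^{n+1})$. Further, $|v_k\nabla h_k|^2\lesssim R\,v_k|\nabla^2v_k|^2$ a.e.\ in $B(0,R)$, so $v_k\nabla h_k\to0$ in $L^2_{\rm loc}(\R^{n+1})$ by \eqref{eqhess}.

Given $\vphi\in C_c^\infty(\R^{n+1})$, apply \eqref{eqparts} to $\vphi_k=\vphi((\cdot-x)/r_k)$ and divide by $r_k^n$. After a change of variables, \eqref{eqgood} gives
$$\int\bigl(v_kh_k\,\Delta\vphi+2v_k\nabla h_k\cdot\nabla\vphi\bigr)\,dm=\frac{\theta_\psi(x)}{r_k^n}\int\vphi_k\,d\sigma+o(1).$$
Therefore
\begin{equation}\label{eqlimit}
\int V_\psi\,\Delta\vphi\,dm=\lim_{k\to\infty}\frac{\theta_\psi(x)}{r_k^n}\int\vphi_k\,d\sigma.
\end{equation}
For $\psi=1$ we have $V_\psi=V$. If $\theta_1(x)$ were zero, $V$ would be a nonnegative harmonic function vanishing at $0$, and hence $V\equiv0$. So $\theta_1(x)\neq0$, and we define
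$$\lambda_\psi=\theta_\psi(x)/\theta_1(x).$$
Comparing \eqref{eqlimit} for $\psi$ and for $1$, we find that $\Delta V_\psi=\lambda_\psi\Delta V$ in the sense of distributions. This is (b), because $\Delta\ell_j^+$ is $|\nabla\ell_j|$ times the surface measure on $P_j$, and the surface measures on distinct hyperplanes are mutually singular.
\end{proof}

\section{The key lemma about the growth of $v$ at the good points}

\begin{lemma}[Key lemma]\label{lemkey}
If $x$ is good, then there is $e\in\{\pm e_1,\dots,\pm e_{n+1}\}$ such that
$$\liminf_{r\to0^+}\frac{v(x+re)}r>0.$$
\end{lemma}

\begin{proof}
Take a nonzero blow-up $V_0=\sum_i\ell_i^+$ at $x$, and choose $e$ with $\nabla\ell_1\cdot e>0$. Write $q(r)=v(x+re)/r$. Since $V_0(te)>0$ for large $t$, we have $\limsup_{r\to0^+}q(r)>0$. Since $\psi_e\geq0$ and $\psi_e(\nabla\ell_1)>0$, Lemma \ref{lemblow}(b) shows that $\lambda_{\psi_e}=a^3$ for some $a>0$.

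We claim that for every blow-up $V$ at $x$,
\begin{equation}\label{eqray}
V(e)>0\quad\Longrightarrow\quad V(te)\geq a(t-1)\ \text{ for all }t\geq1.
\end{equation}
Indeed, let $\ell_i$ and $P_i$ now refer to $V$. As $V(e)>0=V(0)$, there is $i$ with $\ell_i(e)>0\geq\ell_i(0)$, and so $se\in P_i$ for some $s\in[0,1)$. By Lemma \ref{lemblow}(b) there is $j$ with $P_j=P_i$ and $\psi_e(\nabla\ell_j)\geq a^3$, that is, $\nabla\ell_j\cdot e\geq a$. Then
$$V(te)\geq\ell_j(te)=(t-s)\,\nabla\ell_j\cdot e\geq a(t-1),$$
as claimed.

Fix $c$ with $0<c<a/2$ and $c<\limsup_{r\to0^+}q(r)$. Then there is $\tau>0$ such that
\begin{equation}\label{eqstep}
0<r\leq\tau\ \text{ and }\ q(r)\geq c\quad\Longrightarrow\quad q(tr)\geq c\ \text{ for all }t\in[2,4].
\end{equation}
Otherwise we could find $r_k\to0^+$ and $t_k\to t\in[2,4]$ with $q(r_k)\geq c>q(t_kr_k)$. A blow-up $V$ along a subsequence of $r_k$ would satisfy $V(e)\geq c$ and $V(te)\leq ct<at/2\leq a(t-1)$, contradicting \eqref{eqray}.

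Finally, let $0<r\leq\tau$. By the choice of $c$ there is $r'\in(0,r/2]$ with $q(r')\geq c$. The ratio $r/r'$ is a finite product of numbers from $[2,4]$, so repeated use of \eqref{eqstep}, starting at $r'$, gives $q(r)\geq c$.
\end{proof}

\section{The end of the proof of Theorem \ref{teo1}}\label{secend}

We may assume that $E$ is a Borel set. If it is not, we replace it by a Borel set $E'$ with $E\subset E'\subset\partial\Omega$ which has the same outer measure as $E$ for both $\HH^n$ and $\omega$. Then $\omega(E'\cap A)=\omega(E\cap A)$ for all Borel sets $A$, so the hypotheses are preserved.

Suppose first that $\Omega$ is bounded. By \eqref{eqd1}, \eqref{eqd3} and absolute continuity, $0<\Theta^*(\omega,x)<\infty$ for $\omega$-a.e.\ $x\in E$. Since $\omega$ is finite, each such $x$ belongs to $S_M$ for some integer $M$. By Lemma \ref{lemzero} and inner regularity, $\omega$-almost all of $E$ is covered by countably many compact sets $F\subset E$, each of which lies in some $S_M$ and satisfies \eqref{eqF}.

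Fix one of these sets $F$. Its points that are not good form a set of zero $\HH^n$-measure, and hence of zero harmonic measure. By Lemma \ref{lemkey} and the bound $v\lesssim d_F$, each good point belongs to one of the countably many sets
$$F_{e,N}=\{x\in F:\ d_F(x+te)\geq t/N\ \text{ for }0\leq t\leq1/N\},$$
where $e\in\{\pm e_1,\dots,\pm e_{n+1}\}$ and $N$ is a positive integer. Let $\Pi$ be the orthogonal projection onto $e^\perp$. Take $x,x'\in F_{e,N}$ with $|x-x'|\leq1/N$, labeled so that $t=(x'-x)\cdot e\geq0$. Then
$$|(x'-x)\cdot e|=t\leq N\,d_F(x+te)\leq N\,|x+te-x'|=N\,|\Pi x-\Pi x'|.$$
Thus any subset of $F_{e,N}$ of diameter at most $1/N$ is the graph of an $N$-Lipschitz function on a subset of $e^\perp$, and this function has a Lipschitz extension to all of $e^\perp$. Finitely many such subsets cover $F_{e,N}$. This proves the theorem for bounded domains.

If $\Omega$ is unbounded, let $\Omega_N$ and $\omega_N$ be as in \eqref{eqexh}. Since $\omega_N|_E\leq\omega|_E\ll\HH^n|_E$, the bounded case applies to $\Omega_N$ and $E\cap\partial\Omega_N$. It gives a countable union $\Gamma_N$ of Lipschitz graphs with $\omega_N(E\setminus\Gamma_N)=0$. For $\Gamma=\bigcup_N\Gamma_N$ we conclude that
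$$\omega(E\setminus\Gamma)=\lim_{N\to\infty}\omega_N(E\setminus\Gamma)=0,$$
and the proof is complete. \qed

\end{document}
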